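\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newcommand{\pf}{\noindent{\em Proof. }}
\newcommand{\qed}{\hfill$\Diamond$\par\vspace{1.5ex}}
\newcommand{\gz}{\mathbb{Z}}
\newcommand{\af}{\mathbb{A}}
\newcommand{\calm}{\mathcal{M}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calu}{\mathcal{U}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\res}{res}

\title{A birational Torelli theorem for moduli stacks of stable bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent
Let $C$ be a smooth projective curve of genus $g\ge2$ over an algebraically
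closed field $k$, with Jacobian $J$. The stable bundles on $C$ of rank $r$
and determinant $L$ are parametrized both by a stack $\calm$ and by a smooth
variety $M=M(C,r,L)$. The stack is a $\mathbb{G}_m$-gerbe over the variety.
Birationally it therefore amounts to the function field $k(M)$ together with
a Brauer class $\delta$, the obstruction to a universal bundle. This class
vanishes exactly when $h=\gcd(r,\deg L)$ equals $1$ \cite{ramanan}.

How much of $C$ can be seen in these spaces depends on the structure one
retains. Over $\mathbb{C}$ their topology depends on the curve only through
its genus. Siebert and Tian \cite{st} use this, together with the universal
bundle, to find the relations in the cohomology ring for rank two and odd
degree, and they name the lack of a universal bundle as the difficulty in
even degree. The isomorphism class, on the other hand, does determine the
curve for $r\ge2$ and $g\ge3$ \cite{mn}, \cite{kp}, \cite{abgm}. In between
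lies the birational type. Here the basic result is due to King and Schofield
\cite{ks}, see \cite{hoffmann} for the version with stacks: $M(C,r,L)$ is
birational to the product of $M(C,h,\calo)$ with an affine space, compatibly
with the Brauer classes. For $h=1$ the space is thus rational and the curve
is forgotten altogether.

For $h>1$ their theorem leaves one stack for every pair $(C,h)$, and it does
not say which of these are different. The purpose of this paper is to answer
that question up to retraction for all curves, and up to stable birational
equivalence for very general curves of genus at least four.

Let $X$, $X'$ be smooth varieties with Brauer classes $\delta$, $\delta'$.
We call $(X,\delta)$ a {\em stable retract} of $(X',\delta')$ if there are
dense open sets $U\subset X$, $U'\subset X'\times\af^n$ and morphisms
\[
  i:U\longrightarrow U',\qquad \rho:U'\longrightarrow U,\qquad
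  \rho\circ i={\rm id},\qquad \rho^*\delta=\delta'.
\]
Stably birational pairs are stable retracts of each other. Primes will always
refer to a second moduli space $M'=M(C',r',L')$.

\begin{theorem}\label{main}
  The pair $(M,\delta)$ is a stable retract of $(M',\delta')$ if and only if
  $h=h'$ and there are homomorphisms $\varphi:J\rightarrow J'$,
  $\psi:J'\rightarrow J$ with
  \[
    \psi\circ\varphi\ \equiv\ {\rm id}\pmod{h\End(J)}.
  \]
\end{theorem}
There is no restriction on the curves, the ranks or the characteristic. The
main consequence is a converse to the theorem of King and Schofield.

\begin{cor}\label{torelli}
  Let $h>1$.
  \begin{enumerate}
  \item[(a)] $(M,\delta)$ and $(M',\delta')$ are stable retracts of each other
    if and only if $h=h'$ and there is an isogeny $J\rightarrow J'$ of degree
    prime to $h$. In particular the stable birational type of $\calm$
    determines $h$, $g$, and $J$ up to such an isogeny.
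  \item[(b)] If $k=\mathbb{C}$ and $C$ is very general of genus $g\ge4$, then
    $\calm'$ is stably birational to $\calm$ if and only if $h'=h$ and
    $C'\simeq C$.
  \end{enumerate}
\end{cor}
So the stack remembers the curve birationally precisely when there is no
universal bundle. One can also read this as a statement about skew fields:
the division algebra of degree $h$ representing $\delta$ over $k(M)$
determines a very general curve of genus $g\ge4$, even after adjoining
central variables.

Two further consequences deserve mention. Schofield reduced moduli of quiver
representations and of bundles on $\mathbb{P}^2$ birationally to tuples of
matrices modulo conjugation \cite{schofield}. For bundles on a curve with
$h>1$ no such reduction can respect the Brauer classes
(Proposition~\ref{matrices}). In the other direction, the retractions that we
construct say something about the varieties alone: if $h=h'$ and $\varphi$,
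$\psi$ exist, then retract rationality of $M'$ implies that of $M$. Retract
rationality thus depends only on $h$ and on the prime-to-$h$ isogeny class of
the Jacobian. It also descends along any covering $C'\rightarrow C$ of degree
prime to $h$.

We do not decide whether the varieties $M$ are rational for $h>1$. The Brauer
class cannot simply be dropped from Corollary~\ref{torelli}(a), since
$M(C,2,\calo)$ is rational for every complex curve of genus two \cite{nr}. We
also leave open whether an isogeny of degree prime to $h$ always yields a
stable birational equivalence rather than a pair of retractions.

The closest earlier work on the Torelli side is that of Ghosh, Gong and
Lieblich \cite{ggl}. For rank two and trivial determinant they recover the
curve from the isomorphism class of the whole stack by means of the double
cover of the Kummer variety, and in genus two they identify this cover as the
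residue of the gerbe. Our test point in Section~\ref{complete} is built from
the same cover and its analogues in higher rank. Birational maps need not
respect the Kummer locus, however, so a different argument is required. The
use of lifting over local rings to study retractions goes back to Saltman
\cite{saltman}.

\section{Method and notation}
Fix a point $p\in C(k)$, and a bundle $F$ on $C$ of rank $r/h$ with
$(\det F)^{\otimes h}\simeq L$. All fields contain $k$ and are therefore
infinite. The letter $R$ denotes a regular local $k$-algebra, possibly a
field.

Let $A$ be an Azumaya algebra of degree $h$ over $R$. An {\em $A$-sheaf} is a
coherent sheaf on $C_R$ with a left action of $A$. It is an {\em $A$-bundle}
if it is locally free over $\calo$, in which case it is projective over
$A\otimes\calo$ on every affine open set. At a geometric point of $R$ we may
write $A=\End(V)$, and an $A$-bundle becomes $V\otimes E_0$ for an ordinary
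bundle $E_0$. Rank, degree, determinant and stability always refer to $E_0$.
We speak of {\em type $(r,L)$} if rank and determinant are $r$ and $L$ at
every geometric point. For instance $A\otimes F$ has type $(r,L)$. The
following dictionary is standard, and it fixes our choice of sign for
$\delta$.

\begin{lemma}\label{dict}
  \begin{enumerate}
  \item[(a)] A stable $A$-bundle of type $(r,L)$ defines a point $y\in M(R)$
    with $y^*\delta=[A]$, and every such point arises in this way. If $R$ is a
    field, $y$ determines the $A$-bundle up to isomorphism.
  \item[(b)] For every $y\in M(R)$ the class $y^*\delta$ is represented by an
    Azumaya algebra of degree $h$.
  \end{enumerate}
\end{lemma}
\pf
(a) \'Etale locally a splitting $A=\End(V)$ turns an $A$-bundle into a family
of stable bundles. This gives $y$, together with an isomorphism from the gerbe
of splittings of $A$ to $y^*\calm$. Conversely, given such an isomorphism, $V$
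and the universal bundle $\calu$ on $C\times\calm$ have opposite weights, so
$V\otimes\calu$ descends to an $A$-bundle. Over a field, the space of
homomorphisms between two $A$-bundles with the same point $y$ is
one-dimensional by stability, and a generator is an isomorphism.

(b) On $\calm$ there are bundles of weight one and of ranks $r$ and
$\deg L+r(n+1-g)$, namely $\calu_p$ and the direct image of $\calu(np)$ for
$n\gg0$. Given two bundles of weight one on $y^*\calm$, the homomorphisms
from the larger to the smaller form a free $R$-module. Any element with
general reduction is surjective, and its kernel again has weight one. The
Euclidean algorithm thus produces a bundle of weight one and rank $h$. The
endomorphisms of its dual form the required algebra.
\qed

Write $K_0(C_R,A)$ for the Grothendieck group of $A$-bundles. Since $C_R$ is
regular, this is also the Grothendieck group of $A$-sheaves. For a field $K$
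with algebraic closure $\bar K$ put
\[
  N(C_K,A)\ :=\ \ker\Big(K_0(C_K,A)\longrightarrow
  K_0(C_{\bar K},A_{\bar K})=\gz\oplus\Pic(C_{\bar K})\Big).
\]
An $A$-bundle $E$ of type $(r,L)$ on $C_K$ then has an invariant
\[
  e(E)\ :=\ [E]-[A\otimes F]\ \in\ N(C_K,A),
\]
which measures what is left of its class once rank and determinant are fixed.

The proof of Theorem~\ref{main} rests on two facts. First, $e(E)$ is the only
obstruction to lifting $E$ from the residue field of $R$ to $R$ with fixed
determinant. A retraction is nothing but such a lifting of the generic point.
Second, the groups $N$ depend only on the Jacobian modulo $h$, and for cyclic
algebras they are large enough to recover it.

\section{Computations of Grothendieck groups}
Let $\lambda/\kappa$ be a cyclic field extension of degree $h$, with $\sigma$
a generator of the Galois group. Let $\Pi=\lambda[\pi;\sigma]$ be the skew
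polynomial ring, so that $\pi a=\sigma(a)\pi$. Its centre is $\kappa[t]$ with
$t=\pi^h$. The cyclic algebra
\[
  A\ =\ (\lambda/\kappa,\sigma,t)\ =\ \Pi\otimes_{\kappa[t]}K,
  \qquad K=\kappa(t),
\]
has no zero divisors and is hence a division algebra of degree $h$ over $K$.
For a coherent sheaf $X$ on $C_\lambda$ put $\Ind X=A\otimes_\lambda X$. We
identify $J(\lambda)$ with the classes of rank and degree zero in
$K_0(C_\lambda)$.

\begin{prop}\label{cyclic}
  Induction gives an isomorphism
  \[
    \Big\{x\in J(\lambda)\ \Big|\ \sum_{j=0}^{h-1}\sigma^jx=0\Big\}
    \Big/(1-\sigma)J(\lambda)\ \stackrel{\sim}{\longrightarrow}\ N(C_K,A).
  \]
\end{prop}
This is a variant of the fundamental theorem for twisted Laurent extensions
\cite{fh}, and the proof follows the usual lines. By a $\Pi$-sheaf we mean a
coherent sheaf on $C_{\kappa[t]}$ with a compatible action of $\Pi$. We also
view it as a quasi-coherent sheaf on $C_\lambda$ with a semilinear operator
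$\pi$.

\begin{lemma}\label{resolution}
  Every $\Pi$-sheaf $Y$ has a resolution
  \[
    0\longrightarrow\Pi\otimes_\lambda X_1\longrightarrow
    \Pi\otimes_\lambda X_0\longrightarrow Y\longrightarrow0
  \]
  with $X_0$, $X_1$ coherent on $C_\lambda$.
\end{lemma}
\pf
Choose a subsheaf $Y_0\subset Y$, coherent on $C_\lambda$, which generates $Y$
over $\Pi$. Put $Y_n=Y_0+\pi Y_0+\ldots+\pi^nY_0$. The operator $\pi$ induces
surjections $Y_n/Y_{n-1}\rightarrow Y_{n+1}/Y_n$. These sheaves are
noetherian, so the surjections are bijective from some index $n$ on. For this
$n$ consider
\[
  0\longrightarrow\Pi\pi\otimes_\lambda Y_{n-1}\longrightarrow
  \Pi\otimes_\lambda Y_n\longrightarrow Y\longrightarrow0,
  \qquad q\pi\otimes y\longmapsto q\pi\otimes y-q\otimes\pi y.
\]
Filter the first two terms by the degree $m$ in $\pi$, and $Y$ by the
$Y_{n+m}$. In degree $0$ the graded complex is the identity of $Y_n$. In
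degree $m\ge1$ it is
\[
  0\longrightarrow\pi^m\otimes Y_{n-1}\longrightarrow\pi^m\otimes Y_n
  \longrightarrow Y_{n+m}/Y_{n+m-1}\longrightarrow0,
\]
which is exact by the choice of $n$. Finally, $\Pi\pi\otimes_\lambda Y_{n-1}$
is induced from a Galois conjugate of $Y_{n-1}$.
\qed

\noindent
{\em Proof of Proposition~\ref{cyclic}.}
Right multiplication by the unit $\pi$ shows that Galois conjugate sheaves
have isomorphic inductions. Thus $\Ind$ is defined on the group of
coinvariants $K_0(C_\lambda)_\sigma=K_0(C_\lambda)/(1-\sigma)K_0(C_\lambda)$.
The category of $A$-sheaves is the quotient of the category of $\Pi$-sheaves
by the $\kappa[t]$-torsion ones. By Lemma~\ref{resolution}, $\Ind$ is
therefore onto $K_0(C_K,A)$.

For a $\Pi$-sheaf $Y$, the kernel and cokernel of $\pi$ are killed by $t$,
hence coherent on $C_\lambda$. Put
\[
  \res Y\ =\ [Y/\pi Y]-[\ker(\pi|Y)]\ \in\ K_0(C_\lambda)_\sigma.
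\]
This is additive by the snake lemma. A $\kappa[t]$-torsion sheaf $Y$ is itself
coherent on $C_\lambda$, so $\res Y$ is the difference of the classes of $Y$
and of a conjugate of $Y$, which is zero. Hence $\res$ is defined on
$K_0(C_K,A)$, and clearly $\res\circ\Ind={\rm id}$. We conclude that
$K_0(C_\lambda)_\sigma\simeq K_0(C_K,A)$.

The point $p$ gives a decomposition $K_0(C_\lambda)=\gz^2\oplus J(\lambda)$,
with $\sigma$ acting trivially on $\gz^2$. Over $\bar K$ the class $\Ind x$
becomes $\sum_j\sigma^jx$. It vanishes there if and only if $x$ lies in
$J(\lambda)$ and has norm zero.
\qed

We next describe how $N$ depends on the curve. For any $R$ and $A$, a class
$P\in K_0(C\times C')$ defines a homomorphism
\[
  \Phi_P:K_0(C_R,A)\longrightarrow K_0(C'_R,A),\qquad
  \xi\longmapsto Rq'_*(q^*\xi\otimes P),
\]
where $q$, $q'$ are the projections. These maps commute with base change and
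compose by convolution of kernels. For $A=R=k$ the map $\Phi_P$ restricts on
$J(k)$ to the homomorphism $\varphi_P:J\rightarrow J'$ given by the
correspondence $\det P$. Every homomorphism $J\rightarrow J'$ has this form.

\begin{prop}\label{functor}
  Let $A$ be any division algebra of degree $h$ over a field $K$. The map
  $\Phi_P:N(C_K,A)\rightarrow N(C'_K,A)$ depends only on $\varphi_P$ modulo
  $h\Hom(J,J')$. In particular, if $\varphi_Q\varphi_P\equiv{\rm id}$ modulo
  $h$, then $\Phi_Q\Phi_P$ is the identity on $N(C_K,A)$.
\end{prop}
\pf
Let $K_1\subset A$ be a maximal subfield. It splits $A$, and
$\gz\oplus\Pic(C_{K_1})$ injects into $\gz\oplus\Pic(C_{\bar K})$. So
$N(C_K,A)$ dies over $K_1$, and pushing forward shows that it is killed by
$h$.

It remains to see that $\Phi_P$ vanishes on $N(C_K,A)$ if $\varphi_P=0$. In
that case $\det P$ is an exterior product of line bundles. A class of rank
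zero and trivial determinant on the surface $C\times C'$ is a combination of
classes of points, and these are exterior products too. So $P$ is a
combination of classes $a\boxtimes b$. Such a class acts by
$\xi\mapsto\chi(\xi\otimes a)\otimes b$, with the Euler characteristic taken
in $K_0(A)=\gz$. This group injects into $K_0(A_{\bar K})$, so
$\chi(\xi\otimes a)=0$ for $\xi\in N(C_K,A)$. For the last assertion, compare
the convolution of $P$ and $Q$ with the class of the diagonal.
\qed

We shall also need the usual specialization principle.

\begin{lemma}\label{special}
  Let $R$ have fraction field $\Omega$ and residue field $K$. If
  $\xi\in K_0(C_R,A)$ vanishes over $\Omega$, then it vanishes over $K$.
\end{lemma}
\pf
Dividing successively by the members of a regular system of parameters, we
reduce to a discrete valuation ring. By the localization sequence $\xi$ is
then a combination of classes of $A$-sheaves $X$ on the closed fibre. The
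derived restriction of such a sheaf to that fibre has class $[X]-[X]=0$.
\qed

\section{Bundles in a given class}
In this section we pass from classes back to bundles. The tool is a
presentation which allows a bundle to be deformed in a linear family.

\begin{lemma}\label{extension}
  Let $A$ be a central simple algebra of degree $h$ over a field $K$, let
  $E\ne0$ be an $A$-bundle on $C_K$, and let $s\ge1$. For $n\gg0$ there is an
  extension of $A$-bundles
  \[
    0\longrightarrow S\stackrel{\iota}{\longrightarrow}G\longrightarrow E
    \longrightarrow0,\qquad S=A\otimes\calo(-np)^{s},
  \]
  with the following two properties.
  \begin{enumerate}
  \item[(a)] $\Ext^1_A(S,G)=0$.
  \item[(b)] The image of
    $\Hom_A(S,G)\rightarrow\Hom_A(S,E)\rightarrow\Ext^1_A(E,E)$ contains all
    elements of trace zero.
  \end{enumerate}
\end{lemma}
Traces, like ranks, are taken after splitting $A$.
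\vspace{1ex}

\pf
For $\varepsilon\in\Ext^1_A(E,S)$ consider
\[
  \mu_\varepsilon:\Hom_A(S,E)\longrightarrow\Ext^1_A(S,S)\oplus\Ext^1_A(E,E),
  \qquad u\longmapsto(\varepsilon u,u\varepsilon).
\]
Its image lies in the space of pairs whose traces in $H^1(\calo)$ agree.
\vspace{1ex}

\noindent
{\em Claim:} For $n\gg0$ and general $\varepsilon$ the image is this whole
space.
\vspace{1ex}

\noindent
The condition is open in $\varepsilon$ and $K$ is infinite. We may thus pass
to $\bar K$ and work with ordinary bundles, where $S=\calo(-np)^{sh}$. Let
$\omega$ be the canonical bundle. By Serre duality we need an $\varepsilon$
such that the only pairs
\[
  (a,b)\in H^0(\End S\otimes\omega)\oplus H^0(\End E\otimes\omega)
\]
with $a\varepsilon=\varepsilon b$ in $\Ext^1(E,S\otimes\omega)$ are the scalar
pairs $(\theta,\theta)$, $\theta\in H^0(\omega)$. The space of all pairs is
finite-dimensional and independent of $n$. If $(a,b)$ is not a scalar pair,
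then at almost every $x\ne p$ some linear map
$\varepsilon_x:E_x\rightarrow S_x=\bar K^{sh}$ satisfies
$a(x)\varepsilon_x\ne\varepsilon_xb(x)$. Cutting down the dimension step by
step, we find distinct points $x_j\ne p$ and linear maps $\varepsilon_j$,
independent of $n$, such that only the scalar pairs satisfy
$a(x_j)\varepsilon_j=\varepsilon_jb(x_j)$ for all $j$.

Let $D=\sum x_j$, let $z_j$ be a parameter at $x_j$, and let $\varepsilon$ be
the coboundary of the principal part $(\varepsilon_j/z_j)_j$. Then
$a\varepsilon-\varepsilon b$ is the coboundary of the principal part
\[
  \Big(\big(a(x_j)\varepsilon_j-\varepsilon_jb(x_j)\big)/z_j\Big)_j.
\]
For $n\gg0$ we have $\Hom(E,S\otimes\omega(D))=0$, so the latter coboundary
map is injective. This proves the claim.

Let $G$ be the extension with class $\varepsilon$. The trace on
$\Ext^1_A(E,E)$ is surjective, so by the claim
$\Hom_A(S,E)\rightarrow\Ext^1_A(S,S)$ is surjective. Since $\Ext^1_A(S,E)=0$
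for $n\gg0$, we get (a). If $\eta\in\Ext^1_A(E,E)$ has trace zero, the claim
gives $u$ with $\varepsilon u=0$ and $u\varepsilon=\eta$. The first equation
says that $u$ lifts to $G$, which gives (b).
\qed

\begin{prop}\label{dense}
  Let $A$ be a central simple algebra of degree $h$ over $K$ and let
  $U\subset M$ be a dense open set. Every element of $N(C_K,A)$ equals $e(E)$
  for a stable $A$-bundle $E$ of type $(r,L)$ whose point lies in $U(K)$.
\end{prop}
\pf
A class of rank zero is a combination of classes of simple torsion
$A$-sheaves. There is one such sheaf $T_x$ for each closed point $x\in C_K$.
For any $A$-bundle $E\ne0$, both $E/E(-x)$ and $E(x)/E$ are non-zero sums of
copies of $T_x$. Hence $[E]-[T_x]$ and $[E]+[T_x]$ are again classes of
$A$-bundles. Starting from $A\otimes F$ we obtain an $A$-bundle $E$ of type
$(r,L)$ with the prescribed invariant.

Apply Lemma~\ref{extension} to $E$. The embeddings of $S$ as a subbundle of
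$G$ form an open subset $Y$ of the affine space $\Hom_A(S,G)$. All cokernels
of points of $Y(K)$ have class $[G]-[S]=[E]$. Over $\bar K$ the cokernels
define a morphism from $Y$ to the stack of all bundles of type $(r,L)$, which
is smooth and irreducible \cite{hoffmann2}. Up to sign, its differential at
$\iota$ is the map in Lemma~\ref{extension}(b). So the morphism is smooth at
$\iota$, and the preimage of $U$ is a non-empty open subset of $Y_{\bar K}$.
As $K$ is infinite, this subset contains a point of $Y(K)$.
\qed

\begin{prop}\label{lift}
  Let $A_R$ be an Azumaya algebra of degree $h$ over $R$ whose reduction $A$
  over the residue field $K$ is a division algebra. Let
  $\xi\in K_0(C_R,A_R)$ and let $E\ne0$ be an $A$-bundle with $[E]=\xi_K$.
  Then $E$ is the reduction of an $A_R$-bundle of class $\xi$.
\end{prop}
\pf
Every $A_R$-bundle is a quotient of some $A_R\otimes\calo(-mp)^s$. We can
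therefore write
\[
  \xi\ =\ [H]-[A_R\otimes\calo(-mp)^s]
\]
with $H$ an $A_R$-bundle and $s\ge1$. On the affine curve
$C^\circ=C_K\setminus\{p\}$, $A$-bundles are projective modules, and two of
them with the same class are stably isomorphic. After adding copies of
$A_R\otimes\calo(-mp)$ to both terms we may thus assume that
$H_K\simeq E\oplus(A\otimes\calo^s)$ on $C^\circ$.

Choose $0\rightarrow S\rightarrow G\rightarrow E\rightarrow0$ as in
Lemma~\ref{extension}, with this $s$. The sequence splits on $C^\circ$, so
$G\simeq H_K$ there. For $a\gg0$ this isomorphism extends to an exact sequence
\[
  0\longrightarrow G\longrightarrow H_K(ap)\longrightarrow T\longrightarrow0
\]
with $T$ supported at $p$. Now $T$ is a finite-dimensional vector space over
the skew field $A$, on which a parameter at $p$ acts nilpotently. By the
Jordan normal form, $T\simeq\bigoplus_jA\otimes\calo_{n_jp}$. Put
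$T_R=\bigoplus_jA_R\otimes\calo_{n_jp}$.

Since $H(ap)$ is projective on an affine neighbourhood of $p$, the map to $T$
lifts to a map $H(ap)\rightarrow T_R$. It is surjective by Nakayama's lemma,
and its kernel $G_R$ is an $A_R$-bundle with reduction $G$. By
Lemma~\ref{extension}(a) we have $H^1(G(np))=0$, so every section of $G(np)$
lifts to $G_R(np)$. Hence $\iota$ lifts to a map
\[
  A_R\otimes\calo(-np)^s\longrightarrow G_R.
\]
It is the inclusion of a subbundle on the closed fibre, hence everywhere, as
$C_R$ is proper over $R$. Its cokernel $E_R$ is an $A_R$-bundle with reduction
$E$.

Finally, $A_R$ is a local ring, so the restriction of $H$ to $p$ is a free
$A_R$-module. The construction then shows that $[E_R]-\xi$ is an integral
multiple of $[A_R\otimes\calo_p]$. Its degree on the closed fibre is zero, so
$[E_R]=\xi$.
\qed

\section{The retractions}
We begin by recovering the known value of the order of $\delta$, cf.\
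\cite{bbgn}.

\begin{lemma}\label{order}
  On every dense open subset of $M$, and over $k(M)$, the class $\delta$ has
  order $h$. Over $k(M)$ it is represented by a division algebra of degree
  $h$.
\end{lemma}
\pf
Restriction to the function field is injective on Brauer groups of smooth
varieties, so all these orders agree. By Lemma~\ref{dict}(b) the index over
$k(M)$, and with it the order, divides $h$. Now take any cyclic extension
$\lambda/\kappa$ of degree $h$. The algebra $(\lambda/\kappa,\sigma,t)$ has
order $h$, because the $t$-adic valuation of a norm from $\lambda(t)$ is
divisible by $h$. By Proposition~\ref{dense} its class is a pull-back of
$\delta$. So order and index are both equal to $h$.
\qed

The sufficiency of the condition in Theorem~\ref{main} holds in the following
slightly stronger form.

\begin{prop}\label{retraction}
  Suppose that $h=h'$ and $\psi\varphi\equiv{\rm id}$ modulo $h$. Then
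  $(M,\delta)$ is a stable retract of $(V,\delta')$ for every dense open set
  $V\subset M'$.
\end{prop}
\pf
Let $K=k(M)$. Let $A$ be the division algebra representing $\delta$, and let
$E$ be the $A$-bundle of the generic point. Choose $P$, $Q$ with
$\varphi_P=\varphi$ and $\varphi_Q=\psi$. By Proposition~\ref{dense} there is
a stable $A$-bundle $E'$ of type $(r',L')$ on $C'_K$ with
\[
  e(E')\ =\ \Phi_P\,e(E)
\]
whose point $y'$ lies in $V(K)$. Choose generators $a=(a_1,\ldots,a_n)$ of the
field $K$ over $k$. The image of $(y',a)$ is a point of the scheme
$V\times\af^n$ with residue field $K$. Let $R$ be its local ring.

By Lemma~\ref{dict}, the projection to $V$ is given by an Azumaya algebra
$A_R$ of degree $h$ and an $A_R$-bundle $E'_R$. The reduction of $A_R$ has the
same class and degree as $A$, so we may identify the two. The reduction of
$E'_R$ is then isomorphic to $E'$. Consider
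\[
  \xi\ =\ [A_R\otimes F]+\Phi_Q\big([E'_R]-[A_R\otimes F']\big)
  \ \in\ K_0(C_R,A_R).
\]
By Proposition~\ref{functor},
\[
  \xi_K\ =\ [A\otimes F]+\Phi_Q\Phi_P\,e(E)\ =\ [E].
\]
Proposition~\ref{lift} gives an $A_R$-bundle $E_R$ of class $\xi$ with
reduction $E$. It has type $(r,L)$, because the second term of $\xi$ vanishes
at every geometric point. It is stable, because stability is an open
condition. So it defines a point $\rho\in M(R)$ with
$\rho^*\delta=[A_R]=\delta'$ whose reduction is the generic point of $M$.

Spread out $\rho$ to an open subset of $V\times\af^n$. Spread out $(y',a)$ to
a morphism $i$ from a dense open set $U\subset M$ into that subset. Then
$\rho\circ i={\rm id}$, and we take $U'=\rho^{-1}(U)$.
\qed

If $M'$ is retract rational, we can choose $V$ to be a retract of an open
subset of an affine space. The same is then true of $U'$, and hence of $U$.
This is the statement on retract rationality made in the introduction. For a
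covering $C'\rightarrow C$ of degree prime to $h$, take for $\varphi$ the
pull-back and for $\psi$ a suitable multiple of the norm.

\section{Completeness}\label{complete}
It remains to show that there are no retractions other than in the cases just
found. We test a given retraction on one point with values in a field
$\kappa(t)$, where Proposition~\ref{cyclic} applies.

Let $h>1$ and put
\[
  B\ =\ \Big\{(x_j)_{j\in\gz/h}\in J^h\ \Big|\ \sum_jx_j=0\Big\},
\]
with projections $q_j:B\rightarrow J$. The cyclic shift $\sigma$, defined by
$q_j\sigma=q_{j+1}$, has order $h$ on $B$. Define $B'$ and $q'_j$ in the same
way from $J'$.

The variety $B$ is a direct factor of $J^h$. Hence a morphism $u$ from $B$ to
an abelian variety $Z$ has the form $u=c+\sum_ju_jq_j$, with $c$ constant and
$u_j\in\Hom(J,Z)$. The $u_j$ are unique up to adding the same homomorphism to
all of them. So
\[
  \Sigma(u)\ :=\ \sum_ju_j\ \in\ \Hom(J,Z)/h\Hom(J,Z)
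\]
is well defined and additive in $u$. It satisfies
\begin{equation}\label{sigma1}
  \Sigma(q_0)={\rm id},\qquad \Sigma(u\sigma)=\Sigma(u).
\end{equation}
A morphism $x':B\rightarrow J'$ with $\sum_jx'\sigma^j=0$ gives an equivariant
morphism $b=(x'\sigma^j)_j:B\rightarrow B'$. For a morphism
$m=c+\sum_jm_jq'_j$ from $B'$ to $J$ we have $m\circ b=c+\sum_jm_jx'\sigma^j$,
and therefore
\begin{equation}\label{sigma2}
  \Sigma(m\circ b)\ =\ \Sigma(m)\circ\Sigma(x').
\end{equation}

\begin{prop}\label{necessity}
  If $(M,\delta)$ is a stable retract of $(M',\delta')$, then $h=h'$ and there
  are $\varphi$, $\psi$ with $\psi\varphi\equiv{\rm id}$ modulo $h$.
\end{prop}
\pf
Let $i:U\rightarrow U'$ and $\rho:U'\rightarrow U$ be the retraction. Each of
$\delta$, $\delta'$ is a pull-back of the other, so $h=h'$ by
Lemma~\ref{order}. For $h=1$ there is nothing more to prove, so let $h>1$.
\vspace{1ex}

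\noindent
{\em The test point.} Put $\lambda=k(B)$, $\kappa=\lambda^\sigma$,
$K=\kappa(t)$ and $A=(\lambda/\kappa,\sigma,t)$. Rational maps from a smooth
variety to an abelian variety are morphisms, so $J(\lambda)=\Mor(B,J)$, and
likewise for $J'$. The element $q_0\in J(\lambda)$ has norm zero. By
Proposition~\ref{dense} there is a point $y\in U(K)$ given by an $A$-bundle
$E$ with
\[
  e(E)\ =\ \Ind q_0.
\]
Write $i(y)=(y',a)$ with $y'\in M'(K)$ and $a\in K^n$. Then
$y'^*\delta'=y^*\delta=[A]$, so $y'$ is given by an $A$-bundle $E'$. By
Proposition~\ref{cyclic},
\[
  e(E')\ =\ \Ind x'
\]
for some $x':B\rightarrow J'$ of norm zero. Let $b:B\rightarrow B'$ be the
associated equivariant morphism, so that $q'_0\circ b=x'$.
\vspace{1ex}

\noindent
{\em The local ring.} Choose a finite-dimensional $\sigma$-stable $k$-subspace
of $\lambda$ which generates $\lambda$ as a field over $k$, and let $W$ be its
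dual. Together with $b$ we obtain an equivariant rational map
\[
  B\ \dashrightarrow\ B'\times W
\]
which is birational onto its image. Let $\tilde R_0$ be the local ring of
$B'\times W$ at the generic point of the image. Its residue field is
$\lambda$, on which $\langle\sigma\rangle$ acts faithfully. So $\tilde R_0$ is
an \'etale Galois extension of $R_0=\tilde R_0^{\,\sigma}$, and $R_0$ is a
regular local ring with residue field $\kappa$.

Let $R$ be the localization of $R_0[t]$ at the prime generated by the maximal
ideal of $R_0$. Its residue field is $K$, and its fraction field is
$\Omega=k(B'\times W)^\sigma(t)$. Since $t$ is a unit in $R$, the cyclic
algebra $A_R=(\tilde R_0/R_0,\sigma,t)$ is Azumaya over $R$, with reduction
$A$. Induction is defined on $J(\tilde R_0)$ and $J'(\tilde R_0)$ by the same
formula as before, and it commutes with passage to $K$ and to $\Omega$.
\vspace{1ex}

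\noindent
{\em Lifting.} Regard $q'_0$ as an element of $J'(\tilde R_0)$. The class
\[
  [A_R\otimes F']+\Ind q'_0\ \in\ K_0(C'_R,A_R)
\]
reduces to $[E']$. It has type $(r',L')$, because $q'_0$ has norm zero. By
Proposition~\ref{lift}, $y'$ lifts to a point of $M'(R)$ with Brauer class
$[A_R]$. Lift $a$ to $R^n$ in any way. As $R$ is local, the resulting point
lies in $U'(R)$.

Its image under $\rho$ is a point of $U(R)$ with Brauer class $[A_R]$ and
reduction $\rho(i(y))=y$. By Lemma~\ref{dict}(a) it is given by an
$A_R$-bundle $E_R$ of type $(r,L)$ with reduction $E$.
\vspace{1ex}

\noindent
{\em Comparison of the two fibres.} Proposition~\ref{cyclic} also applies over
$\Omega$. It gives $e(E_\Omega)=\Ind m$ for some
\[
  m\ \in\ J\big(k(B'\times W)\big)\ =\ \Mor(B'\times W,J)\ =\ \Mor(B',J).
\]
The last equality holds because $W$ is an affine space. In particular $m$ lies
in $J(\tilde R_0)$, with reduction $m\circ b$. Lemma~\ref{special}, applied to
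$[E_R]-[A_R\otimes F]-\Ind m$, now yields
\[
  \Ind q_0\ =\ \Ind(m\circ b)\qquad\mbox{in }N(C_K,A).
\]
By Proposition~\ref{cyclic} this means that $q_0=m\circ b+u-u\sigma$ for some
$u\in\Mor(B,J)$. From (\ref{sigma1}) and (\ref{sigma2}) we get
\[
  {\rm id}\ =\ \Sigma(m)\circ\Sigma(x')\qquad\mbox{in }\End(J)/h\End(J).
\]
Any representatives $\varphi$ of $\Sigma(x')$ and $\psi$ of $\Sigma(m)$ will
do.
\qed

Propositions~\ref{retraction} and~\ref{necessity} together prove
Theorem~\ref{main}.
\vspace{1.5ex}

\noindent
{\em Proof of Corollary~\ref{torelli}.}
(a) The characteristic polynomial of any $\chi\in\End(J)$ has integral
coefficients, so $\deg({\rm id}+h\chi)\equiv1$ modulo $h$. For $h>1$ the
congruence $\psi\varphi\equiv{\rm id}$ thus makes $\psi\varphi$ an isogeny of
degree prime to $h$, and in particular $g\le g'$. Retractions in both
directions give $g=g'$, and then $\varphi$ is an isogeny of degree prime to
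$h$.

Conversely, for an isogeny $\varphi$ of degree $n$ prime to $h$ there is
$\psi_0$ with $\psi_0\varphi=n$ and $\varphi\psi_0=n$. Multiplying $\psi_0$ by
an inverse of $n$ modulo $h$, we can apply Theorem~\ref{main} in both
directions.

A stable birational equivalence of the stacks induces one of the varieties
which takes $\delta$ to $\pm\delta'$. The sign can be corrected by dualizing
the bundles on $C'$, which changes neither $h'$ nor $J'$.

(b) By a theorem of Bardelli and Pirola \cite{bp}, the Jacobian of a very
general complex curve of genus $g\ge4$ is not isogenous to the Jacobian of any
other curve. With (a) this gives the necessity of the condition. Its
sufficiency is the theorem of King and Schofield.
\qed

The same test separates bundles on curves from matrices. Let $X_n$ be the
quotient by $PGL_n$ of the variety of pairs of $n\times n$ matrices that
generate the matrix algebra. Its points with values in $R$ are the isomorphism
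classes of Azumaya algebras of degree $n$ over $R$ with two given generators.
Let $\delta_n$ be the class of the universal such algebra.

\begin{prop}\label{matrices}
  If $h>1$, then $(M,\delta)$ is not a stable retract of $(X_n,\delta_n)$ for
  any $n$. In particular the two pairs are not stably birational.
\end{prop}
\pf
Suppose there is a retraction. Repeat the proof of
Proposition~\ref{necessity} with the same test point and with $B'$ replaced by
a point. Now $y'\in X_n(K)$ is a pair of generators of a matrix algebra over
$A$. Arbitrary lifts of them generate the corresponding matrix algebra over
$A_R$, so $y'$ again lifts to $R$ with Brauer class $[A_R]$. The rest of the
argument gives $q_0=m+u-u\sigma$ with $m$ constant. Applying $\Sigma$ we find
${\rm id}\in h\End(J)$, which is impossible for $h>1$.
\qed

\end{document}
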